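\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coroll}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{introthm}{Theorem}

\newcommand{\Zl}{\mathbb{Z}_\ell}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\IC}{\mathcal{IC}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{Degree independence of the Hitchin fibration for reductive groups}
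\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, for any reductive group $G$, the direct images of the constant sheaf and of the intersection complex under the Hitchin morphism depend on the degree only through the subgroup that it generates in $\pi_1(G^{ad})$. The isomorphisms hold over the whole Hitchin base and respect cup products. For semisimple $G$, the constant sheaf may be taken with $\Zl$-coefficients for every prime $\ell$. It follows that two degrees generating the same subgroup have the same Decomposition Theorem, and that their Hitchin fibers have isomorphic $\ell$-adic cohomology rings.
\end{abstract}

\section{Introduction}

The way in which the Hitchin fibration depends on the degree is much better understood for vector bundles than for principal bundles. Let $C$ be a smooth projective connected complex curve of genus $g\geq 2$, and let $G$ be a connected reductive group. For $d\in\pi_1(G)$, let $h_d:M_d\to A$ be the Hitchin morphism on the moduli space of semistable $G$-Higgs bundles of degree $d$. If $d$ and $d'$ generate the same subgroup of $\pi_1(G^{ad})$, then the corresponding character varieties are Galois conjugate, so $M_d$ and $M_{d'}$ have isomorphic $\ell$-adic cohomology; see \cite{HRV} for $GL_n$. This argument loses sight of the Hitchin morphism. The degree independence problem is to compare $h_d$ and $h_{d'}$ themselves.

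For $GL_n$ and degrees prime to $n$, there are two kinds of answers, besides the equality of Hodge numbers proved in \cite{GWZ}. De Cataldo--Maulik--Shen--Zhang \cite{dCMSZ} constructed an isomorphism of global cohomology rings that preserves the perverse filtration. Kinjo--Koseki \cite{KK}, building on Maulik--Shen \cite{MS}, constructed an additive isomorphism of rational direct images on $A$. In other degrees their result concerns BPS sheaves, whose relation to intersection complexes is described in \cite{DHS}; see also \cite{MM}. For general $G$, Su \cite{Su} has proved the $P=W$ conjecture under a genericity assumption on local monodromies. That assumption excludes reducible local systems, and $P=W$ concerns global cohomology only.

Our first result solves the problem for every $G$, at the level of sheaves and together with the products. We write $\IC$ for the intersection complex with $\Ql$-coefficients.

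\begin{introthm}[= Theorem \ref{thm: main}]\label{intro: main}
Let $d,d'\in\pi_1(G)$ be degrees whose images generate the same subgroup of $\pi_1(G^{ad})$, and let $\ell$ be a prime. Set $\Lambda=\Ql$ if $\ell$ divides the order of $Z(G)^o\cap G^{der}$, and $\Lambda=\Zl$ otherwise. There are isomorphisms of complexes on $A$
\[
h_{d,*}\Lambda\cong h_{d',*}\Lambda,\qquad h_{d,*}\IC\cong h_{d',*}\IC .
\]
The first respects the units and the cup products. The second respects the module structures over the first.
\end{introthm}

In particular, $\Lambda=\Zl$ for every $\ell$ when $G$ is semisimple. Passing to cohomology gives the following.

\begin{introthm}[= Corollary \ref{cor: main}]\label{intro: cor}
In the situation of Theorem \ref{intro: main}:
\begin{enumerate}
\item The direct images under $h_d$ and $h_{d'}$ of the intersection complexes with $\bQ$-coefficients are isomorphic, and so are those of the constant sheaves $\bQ$.
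\item There are a ring isomorphism $H^*(M_d,\Ql)\cong H^*(M_{d'},\Ql)$ and a compatible module isomorphism $I\!H^*(M_d,\Ql)\cong I\!H^*(M_{d'},\Ql)$. Both preserve the perverse Leray filtrations.
\item For every morphism of varieties $B\to A$, the graded rings $H^*(M_d\times_AB,\Lambda)$ and $H^*(M_{d'}\times_AB,\Lambda)$ are isomorphic, functorially in $B$. This applies to every Hitchin fiber.
\end{enumerate}
\end{introthm}

To our knowledge, the compatibility with products on $A$ is new even for $GL_n$ in coprime degree. For $GL_n$, part (3) says that the compactified Jacobians of degrees $d$ and $d'$ of any spectral curve, possibly reducible or nonreduced, have isomorphic $\Ql$-cohomology rings when $\gcd(n,d)=\gcd(n,d')$. Some hypothesis on the degrees is necessary; see Remark \ref{rem: sharp}.

Our proof uses no support theorem, no Hall algebra and no tautological generators. We reduce modulo a prime $p$ with $pd=d'$ and pass through connections. The idea of changing the degree in this way is due to \cite{dCMSZ}. The Hodge moduli space was used to compare global cohomology in characteristic $p$ in \cite{dCZ,HZ3}. Our main external input is the theorem of Fernandez Herrero--Zhang \cite{HZ2}, which refines \cite{CZ} and extends \cite{dCGZ}: the de Rham moduli space of degree $pd$ is a twist of $M_d$ by a torsor under a connected group scheme. They deduce that the two spaces have isomorphic direct images of $\IC$, and that the direct images of $\overline{\bQ}_\ell$ have isomorphic cohomology sheaves.

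We need two further steps. First, the torsor is killed by $p$, and we prove that a torsion twist of order prime to $\ell$ preserves the direct image of $\Zl$ itself, with its product. (Torsion twists of projective Lagrangian fibrations are studied by Bai \cite{Bai}.) Second, this shows that the de Rham direct image is invariant under scaling of the Hitchin base, although the scaling does not act on connections. The direct image for the Hodge family is therefore constant away from the special fiber, and its nearby cycles can be read off.

\subsection{Notation}\label{sec: notation}

The field $k$ is algebraically closed, and $\ell$ is a prime invertible in $k$. Spaces over $k$ are separated algebraic spaces of finite type. All functors on sheaves are derived. The curve $C$ over $k$ is smooth, projective and connected, of genus $g\geq2$. The group $G$ is obtained from a split connected reductive group over $\bZ$, with Lie algebra $\fg$, Weyl group $W$ and Coxeter number $c(G)$. A prime $p$ is \emph{admissible} if $p\nmid|W|$ and $p>2c(G)-2$. The characteristic of $k$ is always zero or admissible.

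We write $M_{Dol}(C,d)$ and $M_{dR}(C,d)$ for the adequate moduli spaces of semistable $G$-Higgs bundles and $G$-connections of degree $d$, as constructed in \cite{HZ1}. Let $P_1,\dots,P_r$ be homogeneous generators of $k[\fg]^G$ defined over the prime field, of degrees $e_1,\dots,e_r$. They define the proper Hitchin morphism
\[
h_d:M_{Dol}(C,d)\to A(C):=\bigoplus_i H^0(C,\omega_C^{\otimes e_i}).
\]
It is equivariant for the scaling of Higgs fields and the $\Gm$-action on $A(C)$ with weights $e_i$. In characteristic $p$, the relative Frobenius of a $k$-space $X$ is denoted by $Fr:X\to X'$. We put $A':=A(C')=A(C)'$ and write $h'_d$ for the Hitchin morphism of $C'$.

The intersection complex $\IC_X$ is the direct sum of the perverse intersection complexes of the irreducible components of $X$. A universal homeomorphism identifies intersection complexes, and likewise constant sheaves. If $f:X\to Y$ is smooth of relative dimension $n$, then $f^*\IC_Y[n]=\IC_X$.

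A \emph{pair} on a space $B$ consists of $K\in D^b_c(B,\Zl)$ and $I\in D^b_c(B,\Ql)$, with morphisms $\Zl\to K$, $K\otimes K\to K$ and $K\otimes I\to I$. Morphisms of pairs are required to respect these three morphisms. A proper morphism $f:X\to B$ defines, by cup product, the pair
\[
\bK(f):=(f_*\Zl,\ f_*\IC_X).
\]

\section{Torsion twists}

In \S\ref{sec: review} we recall how connections in characteristic $p$ arise from Higgs bundles by twisting. In \S\ref{sec: p-torsion} we check that the torsor involved is killed by $p$. In \S\ref{sec: twists} we show that such a twist does not change the pair $\bK$.

\subsection{Review of the semistable correspondence}\label{sec: review}

Suppose that $k$ has characteristic $p$.

\medskip
\noindent\underline{\textit{Picard stacks.}} Let $J'$ be the regular centralizer on $C'\times A'$. It is a smooth affine commutative group scheme. Its pullback $J:=Fr^*J'$ to $C\times A'$ has a canonical connection. Let $\cP\to A'$ be the stack of $J'$-torsors on $C'$, and let $\cQ\to A'$ be the stack of $J$-torsors on $C$. We denote their group laws by $\otimes$, and the open substacks of fiberwise neutral components by $\cP^o$ and $\cQ^o$.

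\medskip
\noindent\underline{\textit{The $p$-curvature.}} The $p$-curvature of a $J$-torsor with connection descends to a section of $Lie(J')\otimes\omega_{C'}$. We use two facts from \cite[Appendix A]{CZ}, both valid in families. The $p$-curvature is additive for $\otimes$. The functor $F\mapsto(Fr^*F,\nabla^{can})$ is an equivalence from $J'$-torsors to $J$-torsors with a connection of zero $p$-curvature (Cartier descent).

\medskip
\noindent\underline{\textit{Splittings.}} Chen and Zhu define a tautological section $\tau$ of $Lie(J')\otimes\omega_{C'}$. Let $\cH\to A'$ be the stack of $J$-torsors with a connection of $p$-curvature $\tau$. It is a $\cP$-torsor \cite[Thm.\ 3.8]{CZ}, for the action
\[
F\cdot(E,\nabla)=(Fr^*F,\nabla^{can})\otimes(E,\nabla).
\]
Let $\cH^o\subset\cH$ be the open substack where $E$ lies in $\cQ^o$.

\begin{thm}[{\cite[Cor.\ 2.18, Prop.\ 3.6, Thm.\ 3.8(3)]{HZ2}}]\label{thm: HZ}\leavevmode
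\begin{enumerate}
\item For each geometric point $a$ of $A'$, the map $Fr^*:\pi_0(\cP_a)\to\pi_0(\cQ_a)$ is injective.
\item The stacks $\cP^o$ and $\cH^o$ have good moduli spaces $P$ and $H$. With the induced structures, $P\to A'$ is a smooth quasi-projective commutative group scheme with geometrically connected fibers, and $H$ is an \'etale $P$-torsor.
\item For each $d\in\pi_1(G)$, the group scheme $P$ acts on $M_{Dol}(C',d)$, and there is an isomorphism over $A'$
\[
H\times^PM_{Dol}(C',d)\cong M_{dR}(C,pd).
\]
Here the structure morphism $h_{dR}:M_{dR}(C,pd)\to A'$ is defined by the invariants of the $p$-curvature.
\end{enumerate}
\end{thm}

\subsection{The torsor is killed by \texorpdfstring{$p$}{p}}\label{sec: p-torsion}

\begin{defn}
Let $P$ be a commutative group scheme over $B$. A $P$-torsor $H$ is \emph{killed by $n$} if there is a $B$-morphism $\nu:H\to P$ with $\nu(\gamma\cdot y)=\gamma^n\,\nu(y)$ for all points $\gamma$ of $P$ and $y$ of $H$.
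\end{defn}

\begin{prop}\label{prop: p-torsion}
The torsor $H$ of Theorem \ref{thm: HZ} is killed by $p$.
\end{prop}
\begin{proof}
Let $(E,\nabla)$ be an object of $\cH$ over an $A'$-scheme. Its $p$-th tensor power has $p$-curvature $p\tau=0$. By Cartier descent there is a $J'$-torsor $\tilde\nu(E,\nabla)$, functorial in $(E,\nabla)$, such that
\[
(Fr^*\tilde\nu(E,\nabla),\nabla^{can})\cong(E,\nabla)^{\otimes p}.
\]
This defines a morphism $\tilde\nu:\cH\to\cP$. The formula for the action and the uniqueness of descent give
\begin{equation}\label{eq: equivariance}
\tilde\nu(F\cdot(E,\nabla))\cong F^{\otimes p}\otimes\tilde\nu(E,\nabla).
\end{equation}
If $(E,\nabla)$ is a geometric point of $\cH^o$, then $Fr^*\tilde\nu(E,\nabla)\cong E^{\otimes p}$ lies in $\cQ^o$. By Theorem \ref{thm: HZ}(1), the point $\tilde\nu(E,\nabla)$ lies in $\cP^o$. Since $\cP^o$ is open, $\tilde\nu$ restricts to a morphism $\cH^o\to\cP^o$.

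The universal property of good moduli spaces \cite[Thm.\ 6.6]{Alp13} now gives $\nu:H\to P$. By \eqref{eq: equivariance}, the identity $\nu(\gamma\cdot y)=\gamma^p\nu(y)$ holds on $k$-points. It holds as an identity of morphisms because $P\times_{A'}H$ is smooth over $k$ and $P$ is separated.
\end{proof}

\subsection{Direct images of torsion twists}\label{sec: twists}

In this subsection, $B$ is any connected $k$-scheme of finite type, and $u:P\to B$ is a smooth commutative group scheme with geometrically connected fibers. We fix a $P$-torsor $\pi:H\to B$ that is killed by an integer $n$ prime to $\ell$, and a corresponding morphism $\nu:H\to P$. The integer $n$ may be divisible by the characteristic.

The next statement is a derived form, for torsion torsors, of the Homotopy Lemma of Laumon--Ng\^o \cite[Lem.\ 3.2.3]{LN}.

\begin{thm}\label{thm: twist}
Let $f:X\to B$ be a proper morphism with an action of $P$, and let $f^H:X^H=H\times^PX\to B$ be its twist. Then there is an isomorphism of pairs $\bK(f^H)\cong\bK(f)$.
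\end{thm}
\begin{proof}
Let $K$ be a constructible complex on $B$ with coefficients in $\Zl$ or $\Ql$. By Lemma \ref{lem: homology} below, the pullback $\nu^*:u_*u^*K\to\pi_*\pi^*K$ is an isomorphism. Composing its inverse with restriction to the unit section of $P$, we get
\[
\varepsilon_K:\pi_*\pi^*K\to K.
\]
This morphism is natural in $K$, and it is a retraction of the adjunction map $\eta_K:K\to\pi_*\pi^*K$. For a morphism $\alpha:\pi^*K'\to\pi^*K$, set
\[
\overline\alpha:=\varepsilon_K\circ\pi_*(\alpha)\circ\eta_{K'}:\ K'\to K.
\]
Naturality of $\eta$ and $\varepsilon$ gives two properties.
\begin{enumerate}
\item[(a)] If $\alpha=\pi^*\beta$, then $\overline\alpha=\beta$.
\item[(b)] Let $\phi:K\to L$, $\phi':K'\to L'$ and $\gamma:\pi^*L'\to\pi^*L$ satisfy $\gamma\circ\pi^*\phi'=\pi^*\phi\circ\alpha$. Then $\overline\gamma\circ\phi'=\phi\circ\overline\alpha$.
\end{enumerate}

\noindent\textbf{Claim.} If $\alpha$ is an isomorphism, then so is $\overline\alpha$.

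\smallskip
The morphism $\pi$ is smooth and surjective with geometrically connected fibers, so $\pi^*$ is exact and fully faithful on constructible sheaves. Hence the map induced by $\alpha$ on the $i$-th cohomology sheaves is $\pi^*\beta_i$, for an isomorphism $\beta_i:H^i(K')\to H^i(K)$. Apply (b) to the two morphisms
\[
K\longleftarrow\tau_{\leq i}K\longrightarrow H^i(K)[-i]
\]
and to their analogues for $K'$. The first shows that $\overline\alpha$ and $\overline{\tau_{\leq i}\alpha}$ induce the same map on $H^i$. The second, together with (a), shows that this map is $\beta_i$. The Claim follows.

The morphism $(y,x)\mapsto(y,[y,x])$ is an isomorphism $H\times_BX\cong H\times_BX^H$ over $H$. This space is smooth over $X$ and over $X^H$, of the same relative dimension. Proper base change therefore gives an isomorphism of pairs $\alpha:\pi^*\bK(f^H)\cong\pi^*\bK(f)$. By the Claim, the composite
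\[
\bK(f^H)\xrightarrow{\ \eta\ }\pi_*\pi^*\bK(f^H)\xrightarrow{\pi_*\alpha}\pi_*\pi^*\bK(f)\xrightarrow{(\nu^*)^{-1}}u_*u^*\bK(f)\longrightarrow\bK(f)
\]
is an isomorphism on both components. Pullback maps respect units and cup products, so each of the four arrows is a morphism of pairs.
\end{proof}

\begin{lemma}\label{lem: homology}
For every constructible complex $K$ on $B$, the pullback $\nu^*:u_*u^*K\to\pi_*\pi^*K$ is an isomorphism.
\end{lemma}
\begin{proof}
Let $m$ be the relative dimension of $P$. By Poincar\'e duality, $\pi^*$ has the left adjoint $\pi_\sharp=\pi_!(m)[2m]$, which commutes with arbitrary base change. The same holds for $u$. The transformation $\nu^*$ is invertible if and only if the corresponding transformation of left adjoints
\[
\pi_\sharp\pi^*\longrightarrow u_\sharp u^*
\]
is invertible. This last transformation commutes with base change, and its invertibility can be checked on stalks at closed points. We may thus assume that $B=\Spec k$.

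It remains to see that $\nu^*:H^*(P,\Zl)\to H^*(H,\Zl)$ is bijective. A point of $H$ identifies $\nu$ with the composite of $[n]:P\to P$ and a translation. By Chevalley's theorem, $P$ is an extension of a semi-abelian variety $Q$ by a connected smooth unipotent group. Hence $H^*(P,\Zl)=H^*(Q,\Zl)$ is the exterior algebra on the dual of the Tate module of $Q$. So $[n]^*$ acts on $H^i(P,\Zl)$ by the $\ell$-adic unit $n^i$.
\end{proof}

Theorem \ref{thm: HZ}, Proposition \ref{prop: p-torsion} and Theorem \ref{thm: twist} combine to give:

\begin{coroll}\label{cor: dR}
Suppose that $k$ has characteristic $p$, and let $h_{dR}:M_{dR}(C,pd)\to A'$ be as above. There is an isomorphism of pairs $\bK(h_{dR})\cong\bK(h'_d)$. \qed
\end{coroll}

\section{Degree independence}

In \S\ref{sec: hodge} we collect what we need about the Hodge moduli space. In \S\ref{sec: char p} we compare the degrees $d$ and $pd$ in characteristic $p$. Theorem \ref{intro: main} is proved in \S\ref{sec: char 0}, and Theorem \ref{intro: cor} in \S\ref{sec: consequences}.

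\subsection{The Hodge moduli space}\label{sec: hodge}

A $t$-connection is defined like a connection, with the Leibniz rule scaled by $t$. It is a Higgs field for $t=0$ and a connection for $t=1$. The group $\Gm$ acts on $t$-connections by $\lambda\cdot(t,\nabla)=(\lambda t,\lambda\nabla)$.

\begin{thm}[{\cite[Thms.\ 1 and 2]{HZ1}}]\label{thm: hodge}
Consider a smooth projective family of curves with connected geometric fibers over a Noetherian scheme $S$ whose residue characteristics are zero or admissible. The stack of semistable $t$-connections on $G$-bundles of degree $e$ has an adequate moduli space $M_{Hod}(e)$, which is quasi-projective over $\bA^1_S$. If $S=\Spec k$ has characteristic $p$, then the $p$-curvature defines a proper morphism
\[
(h_{Hod},t):M_{Hod}(C,e)\to A'\times\bA^1.
\]
\end{thm}

Adequate moduli spaces commute with arbitrary base change up to universal homeomorphism \cite[Prop.\ 5.2.9]{Alp14}, and up to isomorphism in characteristic zero. In particular, $M_{Dol}(C,e)$ and $M_{dR}(C,e)$ map by universal homeomorphisms onto the fibers at $t=0$ and $t=1$.

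The morphism $h_{Hod}$ is characterized by $Fr^*h_{Hod}(\nabla)=(P_i(\psi_\nabla))_i$, where
\[
\psi_\nabla(\partial)=\nabla(\partial)^{[p]}-t^{p-1}\nabla(\partial^{[p]})
\]
is the $p$-curvature. As in the case of vector bundles \cite{LP}, this has three consequences.
\begin{enumerate}
\item[(H1)] The restriction of $h_{Hod}$ to $M_{dR}(C,e)$ is $h_{dR}$.
\item[(H2)] We have $h_{Hod}(\lambda\cdot x)=\lambda^p\cdot h_{Hod}(x)$ for $\lambda\in\Gm$.
\item[(H3)] The restriction of $h_{Hod}$ to $M_{Dol}(C,e)$ is the composite of $h_e$ and $Fr:A(C)\to A'$.
\end{enumerate}
Indeed, (H1) is the definition of $h_{dR}$, and (H2) follows from $\psi_{\lambda\nabla}=\lambda^p\psi_\nabla$. For (H3), the $p$-curvature of a Higgs field $\varphi$ is $\varphi^{[p]}$. The invariant polynomials $P_i(x^{[p]})$ and $P_i(x)^p$ agree on the Lie algebra of the split maximal torus, because $P_i$ is defined over $\mathbb{F}_p$. So they agree on $\fg$, and $Fr^*h_{Hod}(\varphi)=(P_i(\varphi)^p)_i$, which is (H3).

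\begin{defn}\label{def: product}
A morphism of $k$-spaces $N\to\bA^1$ is \emph{locally a product} if there are a universal homeomorphism $N\to\overline N$ and finitely many diagrams
\[
\overline N\longleftarrow U_j\longrightarrow Z_j\times\bA^1
\]
of \'etale morphisms, all over $\bA^1$, such that the $U_j$ cover the fiber of $\overline N$ over $0$.
\end{defn}

For a space over $\bA^1$, let $i$ be the inclusion of the fiber over $0$, let $\Psi$ be the nearby cycles functor at $0$, and let $sp:i^*\to\Psi$ be the specialization morphism. Recall that $\Psi(K)$ depends only on the restriction of $K$ to $t\neq0$, and that $\Psi$ and $sp$ commute with proper direct images. Being composed of pullbacks and a direct image, $\Psi$ sends pairs to pairs, and $sp$ is a morphism of pairs.

\begin{lemma}\label{lem: acyclic}\leavevmode
\begin{enumerate}
\item If $K$ is a constructible complex on $Z\times\bA^1$ pulled back from $Z$, then $sp:i^*K\to\Psi(K)$ is an isomorphism.
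\item Let $N\to\bA^1$ be locally a product, with fiber $N_0$ over $0$. Then $sp$ is an isomorphism for $\Zl$ and for $\IC_N$, and $i^*\IC_N[-1]\cong\IC_{N_0}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) holds because every constructible complex is universally locally acyclic over a field \cite[Cor.\ 2.16]{Del}.

For (2) we may assume that $N=\overline N$. On $Z_j\times\bA^1$, the complexes $\Zl$ and $\IC[-1]$ are the pullbacks of $\Zl$ and $\IC_{Z_j}$. The assertion about $sp$ is \'etale local, so it follows from (1). Let $V$ be the smooth locus of $(N_0)_{red}$. The charts show that $i^*\IC_N[-1]$ is perverse and is the intermediate extension of its restriction to $V$. They also show that $N_{red}$ is smooth over $\bA^1$ along $V$. So this restriction is the constant perverse sheaf, as required.
\end{proof}

\subsection{Degree independence in positive characteristic}\label{sec: char p}

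\begin{thm}\label{thm: char p}
Let $G$ be semisimple. There is an integer $p_0=p_0(g,G)$ with the following property. If $k$ has characteristic $p>p_0$, then for every curve of genus $g$ over $k$, every $d\in\pi_1(G)$ and every $\ell\neq p$, there is an isomorphism of pairs
\[
\bK(h_d)\cong\bK(h_{pd}).
\]
\end{thm}
\begin{proof}
Take $p_0$ as in Proposition \ref{prop: product} of the appendix. Since $k$ is perfect, we may write the given curve as $C'$. Let $N=M_{Hod}(C,pd)$, which is locally a product over $\bA^1$. Let $q=(h_{Hod},t)$, and consider the pair
\[
\mathbf L:=(q_*\Zl,\ q_*\IC_N[-1])
\]
on $A'\times\bA^1$. We compute $\Psi(\mathbf L)$ in two ways.

\medskip
\noindent\underline{\textit{From the special fiber.}} By Lemma \ref{lem: acyclic}(2) and the properness of $q$, the morphism $sp:i^*\mathbf L\to\Psi(\mathbf L)$ is an isomorphism of pairs. By the same lemma, proper base change and (H3), we have $i^*\mathbf L\cong\bK(Fr\circ h_{pd})$. The Frobenius twist of $M_{Dol}(C,pd)$ is $M_{Dol}(C',pd)$, and
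\[
Fr\circ h_{pd}=h'_{pd}\circ Fr.
\]
On the right, $Fr$ is the relative Frobenius of $M_{Dol}(C,pd)$, which is a universal homeomorphism. Hence
\begin{equation}\label{eq: special}
\Psi(\mathbf L)\cong\bK(h'_{pd}).
\end{equation}

\noindent\underline{\textit{From the other fibers.}} Let $pr$ denote the projection to $A'$, and define
\[
b:A'\times\Gm\to A',\qquad b(a,\lambda)=\lambda^{-p}\cdot a.
\]
This is $pr$ composed with an automorphism, so it is smooth of relative dimension one. Let $N_1$ be the fiber of $N$ at $t=1$. The action map $N_1\times\Gm\to N|_{t\neq0}$ is an isomorphism. By (H2), it identifies $q|_{t\neq0}$ with the base change of $N_1\to A'$ along $b$. By (H1) and Corollary \ref{cor: dR}, we obtain
\[
\mathbf L|_{A'\times\Gm}\cong b^*\bK(h_{dR})\cong b^*\bK(h'_d).
\]
The Hitchin morphism $h'_d$ is $\Gm$-equivariant. Scaling Higgs fields by $\lambda^p$ therefore identifies its base change along $b$ with its base change along $pr$. Thus
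\[
\mathbf L|_{A'\times\Gm}\cong pr^*\bK(h'_d).
\]
Lemma \ref{lem: acyclic}(1) now gives $\Psi(\mathbf L)\cong\bK(h'_d)$. Together with \eqref{eq: special}, this proves the theorem.
\end{proof}

\subsection{Degree independence over the complex numbers}\label{sec: char 0}

\begin{thm}\label{thm: main}
Let $k=\bC$, and let $d,d'\in\pi_1(G)$ be degrees whose images generate the same subgroup of $\pi_1(G^{ad})$. Put $F=Z(G)^o\cap G^{der}$. For every prime $\ell\nmid|F|$ there is an isomorphism of pairs
\[
\bK(h_d)\cong\bK(h_{d'}).
\]
If $\ell$ divides $|F|$, there is such an isomorphism after tensoring with $\Ql$.
\end{thm}
\begin{proof}
\noindent$\bullet$ \underline{Case 1: $G$ is semisimple.} The group $\pi_1(G)$ is finite and injects into $\pi_1(G^{ad})$. Let $n$ be the order of $d$. Then $d'=md$ for some integer $m$ prime to $n$.

Choose a finitely generated subring $R\subset\bC$ over which $C$ has a smooth projective model, and in which $\ell$ and all primes up to $p_0(g,G)$ are invertible. Put $S=\Spec R$. We will enlarge $R$ finitely many times. We may assume that the $P_i$ are defined over $R$ and generate the invariants in every residue characteristic. They define a relative Hitchin base $\cA\to S$.

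For $e\in\{d,d'\}$, let $\cM_e$ be the fiber at $t=0$ of the relative moduli space of Theorem \ref{thm: hodge}. Its base change to $\bC$ is $M_{Dol}(C,e)$. Over $\bC$, the Hitchin morphism on the semistable stack factors through a proper morphism on this space. All objects involved are of finite presentation, so after enlarging $R$ the same holds over $S$. We get a proper morphism $\mathfrak h_e:\cM_e\to\cA$.

After enlarging $R$ again, there is a complex $\mathcal I_e\in D^b_c(\cM_e,\Ql)$ whose restriction to each geometric fiber is the intersection complex. To obtain it, spread out the irreducible components of $M_{Dol}(C,e)$ together with stratifications adapted to their intersection complexes. Then form over $S$ the iterated direct images and truncations of Deligne's formula \cite[Prop.\ 2.1.11]{BBD}. Over a dense open subset of $S$, these operations commute with base change \cite[Thm.\ 1.9]{Del} and produce complexes that are lisse along the strata; see \cite[\S6.1]{BBD}.

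Set $K_e=\mathfrak h_{e,*}\Zl$ and $I_e=\mathfrak h_{e,*}\mathcal I_e$. For a geometric point $s$ of $S$, the morphism $M_{Dol}(C_s,e)\to(\cM_e)_s$ is a universal homeomorphism over $\cA_s$. So the pair $(K_e,I_e)$ restricts on $\cA_s$ to the pair $\bK(h_e)$ of the curve $C_s$. Shrink $S$ so that Lemma \ref{lem: lifting} of the appendix applies to the complexes
\[
\Zl,\quad K_e,\quad K_e\otimes K_e,\quad I_e,\quad K_e\otimes I_e\qquad(e=d,d').
\]

All but finitely many primes occur as residue characteristics of $S$. By Dirichlet's theorem, there is a geometric closed point $s$ of $S$ of characteristic $p\equiv m\pmod n$. Then $pd=d'$, and Theorem \ref{thm: char p} gives an isomorphism of pairs $(K_d,I_d)\cong(K_{d'},I_{d'})$ on $\cA_s$.

Let $\widetilde S$ be the strict henselization of $S$ at $s$. By Lemma \ref{lem: lifting}, the two components of this isomorphism and their inverses extend uniquely to $\cA_{\widetilde S}$. The extensions are mutually inverse and respect the unit, the product and the action. Indeed, each of these assertions is an equality of morphisms between complexes on our list, so it can be checked on $\cA_s$. Finally, the point $\Spec\bC\to S$ lifts to $\widetilde S$. Restricting to it gives the desired isomorphism.

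\medskip
\noindent$\bullet$ \underline{Case 2: $G$ is reductive.} Let $\Lambda=\Zl$ if $\ell\nmid|F|$, and $\Lambda=\Ql$ otherwise. Put $Z=Z(G)^o$, $\overline G=G/Z$ and $T=G/G^{der}$. The morphism $G\to\overline G\times T$ is a central isogeny with kernel $F$. It identifies Lie algebras, Hitchin bases and parabolic reductions, so a Higgs bundle is semistable if and only if its image is. It is injective on $\pi_1$. Let $(\bar d,d_T)$ be the image of $d$.

Every $(\overline G\times T)$-bundle of degree $(\bar d,d_T)$ lifts to $G$, because the obstruction in $H^2(C,F)\cong F$ is the class of its degree modulo $\pi_1(G)$. The lifts all have degree $d$, and they form a torsor under the groupoid of $F$-torsors on $C$. Therefore
\[
\rho:M_{Dol}(C,G,d)\to M_{Dol}(C,\overline G,\bar d)\times M_{Dol}(C,T,d_T)
\]
is the quotient by the finite group $\Gamma=H^1(C,F)$. As $|\Gamma|$ is invertible in $\Lambda$, we have $(\rho_*\Lambda)^\Gamma=\Lambda$ and $(\rho_*\IC)^\Gamma=\IC$.

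The group $\Gamma$ acts through the abelian variety of $Z$-bundles of degree zero, which acts on $M_{Dol}(C,G,d)$ over the Hitchin base. A connected group acts trivially on the cohomology of each fiber with coefficients in an equivariant complex. So $\Gamma$ acts trivially on the stalks of the cohomology sheaves of $h_{d,*}\Lambda$ and $h_{d,*}\IC$. It follows that pullback by $\rho$ is an isomorphism of pairs, with coefficients in $\Lambda$,
\[
\bK(h_{\overline G,\bar d})\boxtimes\bK(h_{T,d_T})\cong\bK(h_{G,d}).
\]
The second factor does not depend on $d_T$, as one sees by tensoring with a fixed $T$-bundle. The group $\overline G$ is semisimple with adjoint group $G^{ad}$, so Case 1 applies to the first factor.
\end{proof}

\subsection{Decomposition Theorems and cohomology rings}\label{sec: consequences}

We keep the assumptions of Theorem \ref{thm: main} and the ring $\Lambda$ from its proof, and we write $M_d=M_{Dol}(C,d)$ and $A=A(C)$.

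\begin{coroll}\label{cor: main}\leavevmode
\begin{enumerate}
\item In the constructible derived category of $A(\bC)$ with $\bQ$-coefficients, we have $h_{d,*}\IC_\bQ\cong h_{d',*}\IC_\bQ$ and $h_{d,*}\bQ\cong h_{d',*}\bQ$.
\item There are a ring isomorphism $H^*(M_d,\Ql)\cong H^*(M_{d'},\Ql)$ and a compatible module isomorphism $I\!H^*(M_d,\Ql)\cong I\!H^*(M_{d'},\Ql)$, both preserving the perverse Leray filtrations.
\item For every morphism of varieties $B\to A$ there is an isomorphism of graded rings $H^*(M_d\times_AB,\Lambda)\cong H^*(M_{d'}\times_AB,\Lambda)$, functorial in $B$.
\end{enumerate}
\end{coroll}
\begin{proof}
Part (2) follows from Theorem \ref{thm: main} by taking hypercohomology, since the perverse filtration is functorial in the complex. For (3), pull back to $B$ and use proper base change.

For (1), let $K$ and $K'$ be the two complexes to be compared. The $\bQ$-vector space $V=\Hom(K,K')$ is finite dimensional, and $V\otimes\Ql=\Hom(K\otimes\Ql,K'\otimes\Ql)$. By Theorem \ref{thm: main} and the comparison of the \'etale and classical topologies, $V\otimes\Ql$ contains an isomorphism. A morphism is invertible exactly when it is invertible on the stalk cohomology at one point of each connected stratum. This is the nonvanishing of a polynomial on $V$ with rational coefficients. The polynomial is nonzero, so it is nonzero at some point of $V$.
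\end{proof}

\begin{remark}\label{rem: sharp}
The hypothesis on the degrees cannot be dropped. For $G=PGL_2$ and $g=2$, the space $M_0$ has no odd intersection cohomology \cite{FM}, while $M_1$ is an orbifold with $b_3=4$ \cite{Hit}. We do not prove a converse to Theorem \ref{thm: main} for general $G$, and we do not claim that our isomorphisms respect Hodge structures.
\end{remark}

\appendix
\section{Spreading out}

This appendix contains the two statements used to move between characteristics. The first rests on a theorem of Simpson \cite[Thm.\ 9.1]{Sim}. Over $\bC$, consider the Hodge moduli space of $G$-bundles with vanishing rational Chern classes. Then each point over $t\in\bA^1$ has an \'etale neighborhood that is \'etale, over $\bA^1$, over the product of the fiber at $t$ with $\bA^1$. For a semisimple group and a curve, the condition on Chern classes holds in every degree.

\begin{prop}\label{prop: product}
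Let $G$ be semisimple. There is an integer $p_0(g,G)$ such that every prime $p>p_0(g,G)$ is admissible and has the following property. For every curve $C$ of genus $g$ over an algebraically closed field of characteristic $p$, and every $e\in\pi_1(G)$, the morphism $M_{Hod}(C,e)\to\bA^1$ is locally a product.
\end{prop}
\begin{proof}
Since $\pi_1(G)$ is finite, we may fix $e$. Let $S$ be the Hilbert scheme of smooth tricanonical curves of genus $g$ over $\bZ$, with the finitely many non-admissible primes inverted. Let $\mathcal N\to\bA^1_S$ be the relative moduli space of Theorem \ref{thm: hodge}. For a geometric point $s$ of $S$, the morphism $M_{Hod}(C_s,e)\to\mathcal N_s$ is a universal homeomorphism. Call $s$ \emph{good} if $\mathcal N_s$ has \'etale charts as in Definition \ref{def: product}.

Let $S_1\subset S$ be an integral closed subscheme whose function field has characteristic zero, and embed this field in $\bC$. The resulting complex point is good by Simpson's theorem. Its finitely many charts are defined over a finitely generated subring $R\subset\bC$, equipped with a dominant morphism $\Spec R\to S_1$. After enlarging $R$, they are \'etale and cover the fiber $t=0$. The image of $\Spec R$ contains a dense open subset of $S_1$. Every geometric point of this open subset lifts to $\Spec R$, and is therefore good.

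By Noetherian induction, the geometric points that are not good lie on finitely many integral closed subschemes of $S$ whose function fields have positive characteristic. Take $p_0$ larger than these characteristics and than the non-admissible primes.
\end{proof}

\begin{lemma}\label{lem: lifting}
Let $S$ be an integral scheme of finite type over $\bZ[1/\ell]$, and let $a:\cA\to S$ be of finite type. Fix finitely many constructible complexes on $\cA$, each with coefficients in $\Zl$ or $\Ql$. After replacing $S$ by a dense open subset, the following holds. For any two of these complexes $K,L$ with the same coefficients, and any geometric point $s$ of $S$ with strict henselization $\widetilde S$, the restriction map
\[
\Hom(K|_{\cA_{\widetilde S}},L|_{\cA_{\widetilde S}})\longrightarrow\Hom(K|_{\cA_s},L|_{\cA_s})
\]
is bijective.
\end{lemma}
\begin{proof}
By choosing integral models we reduce to $\Zl$-coefficients. Over a dense open subset of $S$, the formation of $E=a_*\mathcal{H}om(K,L)$ commutes with every base change on $S$. Indeed, whether the base change morphisms are isomorphisms can be checked after derived reduction modulo $\ell$, where it is \cite[Thm.\ 1.9 and 2.10]{Del}. The map in the statement is then $H^0(\widetilde S,E)\to H^0(E_s)$. It is bijective because $\widetilde S$ is strictly henselian.
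\end{proof}

\end{document}
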